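# On the existence of toric degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that not every smooth complex projective variety has a toric degeneration, even if the polarization may be chosen freely and the toric fibre may be non-normal. A very general hypersurface of dimension $n\ge2$ and degree $d$ has one if and only if $d\le 2n+1$. More precisely, the least number of components in a semi-toric degeneration is $\max(1,d-2n)$. In contrast, every polarized projective variety over $\overline{\mathbb F}_p$ has a toric degeneration, and over every other algebraically closed field some normal projective variety has none. We also construct a normal fourfold that lies in no irreducible flat projective family with a toric fibre. Finally, we construct toric degenerations of all K3 surfaces, Fano threefolds and Mukai manifolds.

## 1. Introduction

Escobar, Harada and Manon [EHM] construct families of mutation-related toric degenerations of a single projective variety. Their work, the wall-crossing theory of [EH], and the integrable systems of [HK] all rest on full-rank valuations with finitely generated value semigroup. Such valuations give toric degenerations by [An]. The underlying question is whether every projective variety has one.

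Kaveh and Manon ask in [KM, Problem 1] for an embedding of an arbitrary projective variety whose tropicalization has a prime cone of maximal dimension. Such a cone would give a toric degeneration. Kaveh, Manon and Murata [KMM] call the polarized existence problem "an important and fundamental question". We answer the existence question over every algebraically closed field.

### Conventions

The ground field $k$ is algebraically closed. Varieties are integral, and toric varieties need not be normal. Put $O=k[[t]]$ and $\mathbb K=k((t))$.

A **degeneration** of a projective variety $X$ is a flat projective $O$-scheme $\mathcal X$ with $\mathcal X_{\mathbb K}\cong X_{\mathbb K}$. It is **toric** if its special fibre is a toric variety. It is **semi-toric** if its special fibre is reduced and all components are toric varieties. We fix no polarization and require no equivariance. After base change, this includes every flat projective family over a smooth curve whose geometric generic fibre is $X$.

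A **graded domain** is a finitely generated $\mathbb N$-graded $k$-domain $R$ with $R_0=k$. A valuation on $R$ is **Khovanskii-finite** if it is homogeneous, has rank $\dim R$, and has finitely generated value semigroup.

### Previous results

- In characteristic zero, every polarized variety degenerates to a variety with a torus action of complexity one [KMM].
- Some *polarized* curves have no equivariant toric degeneration [KMM, IW]. These examples depend on the polarization: every curve has a toric degeneration for $\mathcal O(p)$, with $p$ a smooth point.
- A general hypersurface of degree $d$ in $\mathbb P^{n+1}$ has a toric Gröbner degeneration after a *linear* change of coordinates if and only if $d\le 2n+1$ (Ilten–Lautsch [IL]). This leaves open generators of higher degree and all other degenerations.
- Fano manifolds of coindex at most $2$ have Khovanskii-finite valuations (Jow [Jo]).
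- Every embedded projective variety that is smooth in codimension one has a semi-toric degeneration [CFL].

To my knowledge, no projective variety was known to have no toric degeneration.

### Results

**Theorem A.** *Let $n\ge2$, and let $X\subset\mathbb P^{n+1}_{\mathbb C}$ be a hypersurface of degree $d$ whose coefficients are algebraically independent over $\mathbb Q$. The least number of components of the special fibre in a semi-toric degeneration of $X$ is*
$$\max(1,\ d-2n).$$
*In particular, $X$ has no toric degeneration if $d\ge 2n+2$.*

Existence for $d\le2n+1$ is due to [IL]. For $d\ge 2n+2$, no graded domain with $\operatorname{Proj}R\cong X$ has a Khovanskii-finite valuation, and [KM, Problem 1] has no solution for $X$. The first example is a very general sextic surface. These varieties are smooth, arithmetically Cohen–Macaulay Mori dream spaces, so they have all the properties established in [EHM, Theorem B].

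**Theorem B.** *Fix $n\ge2$. The following are equivalent.*

1. *The field $k$ is the algebraic closure of a finite field.*
2. *Every graded domain of dimension $n+1$ over $k$ has a Khovanskii-finite valuation.*
3. *Every normal projective $n$-fold over $k$ has a toric degeneration.*

One can weaken the question by letting the variety move in moduli. The answer is still negative.

**Theorem C.** *There is a normal complex projective fourfold $X$, with one singular point, such that no flat projective family over an irreducible variety has both $X$ and a toric variety among its fibres.*

The last two theorems are over $\mathbb C$.

**Theorem D.** *Let $X$ be smooth and projective, with $L$ ample. The ring $\bigoplus_m H^0(X,L^m)$ has a Khovanskii-finite valuation in each of the following cases:*

1. *$X$ is a K3 or Enriques surface;*
2. *$X$ is a rational surface and $K_X\cdot L<0$;*
3. *$n=\dim X\ge3$ and $-K_X=(n-2)L$. This covers all Fano threefolds and all Mukai manifolds.*

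**Theorem E.** *Let $Y$ be a smooth projective $n$-fold with irregularity $q$ and a nonzero holomorphic $p$-form, $p\ge2$. Every semi-toric degeneration of the blow-up of $Y$ at $s$ very general points has at least $(ps-q)/n$ components.*

Thus every K3 surface has a toric degeneration, but its blow-up at two very general points has none.

The negative results come from a new obstruction in the Chow group of zero-cycles (§2). They use only the following property of the special fibre:

$(*)$ *It is generically reduced, and on each component a general pair of points lies on a rational curve.*

## 2. The obstruction

For a projective $k$-variety $Y$, let $\mathrm{sp}:CH_0(Y_{\mathbb K})\to CH_0(Y)$ be the specialization map [Fu, §20.3]. It sends a $\mathbb K$-point to its limit and fixes classes defined over $k$. It commutes with Chern classes of line bundles on $Y_O$.

**Theorem 2.1.** *Let $\mathcal X\subset\mathbb P^N_O$ be a closed subscheme, flat over $O$, with integral generic fibre of dimension $n$ and hyperplane class $H$. Suppose its special fibre satisfies $(*)$ and has components $Z_1,\dots,Z_r$.*

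*Let $\pi:X'\to\mathcal X_{\mathbb K}$ be a birational morphism of projective varieties, and let $f:X'\to Y_{\mathbb K}$ be a morphism. Then there are $y_1,\dots,y_r\in Y(k)$ with*
$$\mathrm{sp}\bigl(f_*((\pi^*H)^n)\bigr)=\sum_{i=1}^r\deg(Z_i)\,[y_i].$$

*Proof.* The special fibre is generically reduced, so the local ring of $\mathcal X$ at the generic point of $Z_i$ is a discrete valuation ring with uniformizer $t$. Since $Y$ is proper, $f\circ\pi^{-1}$ extends to a morphism $\psi:U\to Y_O$ on an open set $U\subset\mathcal X$ meeting every $Z_i$.

The closure of a proper closed subset of $\mathcal X_{\mathbb K}$ has special fibre of dimension less than $n$. We may therefore shrink $U$ so that $\pi$ is an isomorphism over $U_{\mathbb K}$. We may also assume that the special fibre of $U$ is a disjoint union of smooth dense open sets $U_i\subset Z_i$.

If two points of $U_i$ lie on a rational curve in $Z_i$, their images under $\psi$ are rationally equivalent. After shrinking $U_i$, any two of its points are joined in this way to a common general point. So all points of $\psi(U_i)$ have the same class $[y_i]$.

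Choose a general linear subspace $\Lambda\subset\mathbb P^N_k$ of codimension $n$. It meets the special fibre transversally, in $\deg Z_i$ points of each $U_i$ and nowhere else. Hence $\mathcal X\cap\Lambda_O$ is finite and étale over $O$. It is therefore a disjoint union of sections, all contained in $U$.

The generic points of these sections, viewed on $X'$, represent $(\pi^*H)^n$. Apply $\psi$ to the sections and set $t=0$. ∎

**Corollary 2.2.** *Suppose a smooth projective $n$-fold $X$ has a degeneration whose special fibre satisfies $(*)$ and has $r$ components. Then there are an ample line bundle $L$, points $x_i\in X$, and integers $m_i>0$ with*
$$L^n=\sum_{i=1}^r m_i[x_i]\quad\text{in }CH_0(X).$$

*Proof.* Take $Y=X$ and $X'=X_{\mathbb K}$. The bundle $H$ extends to the regular scheme $X_O$. Let $L$ be the restriction of this extension to $X$. Then $\mathrm{sp}(H^n)=L^n$. The bundle $L$ is ample because $L_{\mathbb K}$ is numerically equivalent to $H$. ∎

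## 3. A construction

For $r=1$, the next proposition is a variant of [AKL, Proposition 14] and [KMM, Proposition 3.1]. For $r>1$ we use a minimum of valuations, an idea also used in [CFL].

**Proposition 3.1.** *Let $R$ be a graded domain with $X=\operatorname{Proj}R$ of dimension $n\ge1$. Let $L=\mathcal O_X(a)$ for a sufficiently divisible $a>0$. Suppose*
$$X=Y_0\supset Y_1\supset\dots\supset Y_n$$
*are reduced closed subschemes such that:*

- *$Y_i$ is irreducible of dimension $n-i$ for $i<n$, and $Y_n$ consists of $r$ points;*
- *$Y_i$ is the zero set of a section of a positive power of $L|_{Y_{i-1}}$;*
- *$Y_{i-1}$ is regular at the generic points of $Y_i$.*

*Then $X$ has a semi-toric degeneration with at most $r$ components. If $r=1$, then $R$ has a Khovanskii-finite valuation whose Newton–Okounkov body is a simplex.*

*Proof.* High powers of the given sections lift to $R$. So there are $s_0,\dots,s_n\in R_e$, for some $e$, with no common zero on $X$ and with $Y_i=\{s_1=\dots=s_i=0\}$ as sets. The ring $R$ is finite over the polynomial ring $S=k[s_0,\dots,s_n]$, and $X\to\mathbb P^n$ is finite.

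Let $w$ be the lexicographic monomial valuation on $k(\mathbb P^n)$ with $w(s_i/s_0)=\epsilon_i$, the $i$-th basis vector of $\mathbb Z^n$.

*Step 1: $w$ has at most $r$ extensions to $k(X)$.* Let $v$ be an extension. Its rank-one coarsening is centred over the generic point of $\{s_1=0\}\subset\mathbb P^n$, hence at the generic point of $Y_1$. The local ring there is a discrete valuation ring, so the coarsening is equivalent to $\operatorname{ord}_{Y_1}$.

Thus $v$ is determined by the valuation it induces on $k(Y_1)$. Repeat the argument along the chain. The only choice is that of a point of $Y_n$.

Call the extensions $v_j$, with values in $\mathbb Q^n$. For $0\ne f\in R_m$ put
$$v_j(f)=\tfrac1e\,v_j(f^e/s_0^m),\qquad \nu(f)=\min_j v_j(f).$$
All these values lie in one lattice $\Lambda\subset\mathbb Q^n$.

*Step 2: the pair $(m,\nu(f))$ lies in the cone $\Sigma$ generated by $(e,0),(e,\epsilon_1),\dots,(e,\epsilon_n)$.* Let $T^b+c_1T^{b-1}+\dots+c_b$ be the minimal polynomial of $h=f^e/s_0^m$ over $k(\mathbb P^n)$. Extend $w$ to an algebraic closure. The set of values of the roots is the set of the $v_j(h)$. The Newton polygon therefore gives
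$$\min_j v_j(h)=\min_i\, w(c_i)/i.$$

Since $f^e$ is integral over the normal ring $S$, we have $c_is_0^{mi}\in S$. So $c_i$ is a polynomial of degree at most $mi$ in $s_1/s_0,\dots,s_n/s_0$. Hence $\nu(f)$ has nonnegative coordinates with sum at most $m/e$, as claimed.

*Step 3: the associated graded ring.* The function $\nu$ defines a multiplicative filtration on the spaces $R_m$. Let $A_j$ be the image of the natural ring map $\operatorname{gr}_\nu R\to\operatorname{gr}_{v_j}R$. By the definition of $\nu$, the map $\operatorname{gr}_\nu R\to\prod_j A_j$ is injective.

Each $v_j$ has residue field $k$. So $A_j$ is a $(\mathbb Z\times\Lambda)$-graded domain with pieces of dimension at most one. It is therefore a semigroup algebra $k[\Gamma_j]$.

The semigroup $\Gamma_j$ contains the listed generators of $\Sigma$ and lies in $\Sigma\cap(\mathbb Z\times\Lambda)$. Thus $A_j$ is a finite module over $k[\bar s_0,\dots,\bar s_n]$. So is the submodule $\operatorname{gr}_\nu R\subset\prod_j A_j$.

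It follows that $\operatorname{gr}_\nu R$ is finitely generated and reduced, and that its Proj is the union of the toric varieties $\operatorname{Proj}A_j$. If $r=1$, then $\nu$ together with the degree is the required valuation.

*Step 4: the family.* This step is standard; compare [An]. Lift homogeneous generators of $\operatorname{gr}_\nu R$ to homogeneous elements $f_1,\dots,f_l\in R$. They generate $R$, since each $R_m$ is finite-dimensional. Write $R=k[y]/I$ and $\operatorname{gr}_\nu R=k[y]/J$, and give $y_i$ the weight $\nu(f_i)$.

The initial ideal of $I$ lies in $J$ and has the same Hilbert function, so it equals $J$. Choose finitely many elements of $I$ whose initial forms generate $J$. Then choose an integral linear form $\lambda$ on $\Lambda$ that selects the same initial forms for these elements. We get $\operatorname{in}_\lambda I\supset J$, and Hilbert functions again give equality. The Gröbner degeneration for $\lambda$ is the desired family. ∎

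## 4. Hypersurfaces and blow-ups

We detect zero-cycles with differential forms, following Mumford [Mu]. For hypersurfaces we use Voisin's twisted vector fields [Vo]. Results close to Proposition 4.2 appear in [Vo, Fa, CLS, HKM]. We give a direct proof of the version needed here.

Fix a subfield $k_0\subset\mathbb C$. An *absolute $q$-form* on a smooth complex variety $X$ is a section of $\Omega^q_{X/k_0}$. In étale coordinates $z_i$,
$$\Omega^1_{X/k_0}=(\mathcal O_X\otimes_{\mathbb C}\Omega^1_{\mathbb C/k_0})\oplus\bigoplus_i\mathcal O_X\,dz_i.$$
For $x\in X(\mathbb C)$ write $\omega(x)=x^*\omega\in\Omega^q_{\mathbb C/k_0}$, and extend linearly to zero-cycles.

**Lemma 4.1.** *Let $X$ be smooth and projective of dimension $n$.*

1. *For a global absolute form $\omega$, the map $z\mapsto\omega(z)$ factors through $CH_0(X)$.*
2. *Suppose $X\subset\mathbb P^{n+1}$, with hyperplane class $h$. Let $\eta$ be a rational absolute form on $\mathbb P^{n+1}$, regular off $X$. Suppose that locally along $X$ we have $\eta=\frac{df}{f}\wedge\alpha$, with $f$ a local equation of $X$ and $\alpha$ regular. Then the forms $\alpha|_X$ glue to a form $\omega$ with $\omega(h^n)=0$.*

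*Proof.* Let $B$ be a smooth projective curve with a rational absolute $(q+1)$-form. Suppose that near each point $b$ the form equals $\frac{du}{u}\wedge\alpha_b$ plus a regular form, where $u$ is a local parameter and $\alpha_b$ is regular. Its image under the natural map
$$\Omega^{q+1}_{B/k_0}\to\Omega^1_{B/\mathbb C}\otimes_{\mathbb C}\Omega^q_{\mathbb C/k_0}$$
has residue $\alpha_b(b)$ at $b$. The residue theorem gives $\sum_b\alpha_b(b)=0$.

For (1), apply this to $\frac{dg}{g}\wedge\omega|_B$, where $B\to X$ is a morphism and $g\in\mathbb C(B)^*$. It gives $\omega(\operatorname{div}g)=0$.

For (2), note that if $\frac{df}{f}\wedge\alpha$ is regular, then $\alpha$ lies in the ideal generated by $f$ and $df$, so $\alpha|_X=0$. Hence the restrictions glue. Now apply the residue theorem to the restriction of $\eta$ to a line transversal to $X$. ∎

**Proposition 4.2.** *Let $X$ be as in Theorem A. If $r\le d-2n-1$, then any $r$ distinct points of $X$ are linearly independent in $CH_0(X)_{\mathbb Q}/\mathbb Q h^n$.*

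*Proof.* Take $k_0=\mathbb Q$, and let $p$ be one of the points. We construct a global absolute form that vanishes on $h^n$ and at the other points, but not at $p$.

Write the equation of $X$ as $F=\sum a_\alpha x^\alpha$. Change coordinates by a matrix whose entries are algebraically independent over the field generated by the $a_\alpha$ and the coordinates of $p$. The new coefficients are still algebraically independent over $\mathbb Q$. Moreover, $p=(1:p_1:\dots:p_{n+1})$ with the $p_i$ algebraically independent over $\mathbb Q$.

Let $V\subset\Omega^1_{\mathbb C/\mathbb Q}$ be the vector space with basis $da_\alpha$, and let $N=\dim V$. Let $\partial_\alpha$ be the dual basis. Put
$$\theta=\sum x^\alpha\,da_\alpha,\qquad \mathrm{vol}=\bigwedge_\alpha da_\alpha.$$
For a multi-index $\gamma$ with $|\gamma|=d-1$, consider
$$\xi=x_i\,\partial_{\gamma+\epsilon_j}-x_j\,\partial_{\gamma+\epsilon_i}.$$
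Each such $\xi$ is linear in $x$ and annihilates $\theta$. Modulo the values $\xi(p)$, every $\partial_\alpha$ is a multiple of $\partial_{d\epsilon_0}$. So these values span the hyperplane $\theta(p)^\perp\subset V^*$.

For linear combinations $\xi_1,\dots,\xi_n$ of these elements, put
$$\beta=\iota_{\xi_1}\cdots\iota_{\xi_n}\mathrm{vol}.$$
Then $\beta$ has degree $n$ in $x$, and $\theta\wedge\beta=0$. Completing $\theta(p)$ to a basis of $V$ shows that the values $\beta(p)$ span $\theta(p)\wedge\bigwedge^{N-n-1}V$. From now on we allow $\beta$ to be any linear combination of these forms.

Since $r-1\le d-2n-2$, there is a homogeneous polynomial $P$ of degree $d-2n-2$ that vanishes at the other points but not at $p$. Define
$$\eta=\frac{P}{F}\Bigl(\sum_i(-1)^ix_i\,dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_{n+1}\Bigr)\wedge\beta.$$
This has degree zero. So it is a rational absolute form on $\mathbb P^{n+1}$, regular off $X$.

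In a standard affine chart, let $f$ be the dehomogenized equation and put $f_j=\partial f/\partial z_j$. Then $df=\sum f_j\,dz_j+\theta$. At each point of $X$ some $f_j$ is nonzero, say $f_{n+1}$. Since $\theta\wedge\beta=0$,
$$\eta=\pm\frac{df}{f}\wedge\frac{P}{f_{n+1}}\,dz_1\wedge\dots\wedge dz_n\wedge\beta.$$
Lemma 4.1 gives a global form $\omega$ on $X$ with $\omega(h^n)=0$. It vanishes wherever $P$ does.

Differentiating $f(p)=0$ gives $\theta(p)=-\sum f_j(p)\,dp_j$. So if $\beta(p)=\theta(p)\wedge\tau$, then
$$\omega(p)=\pm P(p)\,dp_1\wedge\dots\wedge dp_{n+1}\wedge\tau.$$
Here $\tau\in\bigwedge^{N-n-1}V$ is arbitrary. The $dp_i$ are linearly independent, and the image of $V$ modulo their span has dimension at least $N-n-1$. Hence some $\tau$ gives $\omega(p)\neq0$. ∎

### Proof of Theorem A

*Lower bound.* We may assume $d\ge 2n+2$. By the Lefschetz and Noether–Lefschetz theorems, $\operatorname{Pic}X=\mathbb Zh$. The latter theorem applies because all hypersurfaces as in Theorem A are conjugate under $\operatorname{Aut}\mathbb C$.

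By Corollary 2.2, a semi-toric degeneration with $r$ components expresses a multiple of $h^n$ as a positive combination of at most $r$ distinct points. Proposition 4.2 gives $r\ge d-2n$.

*Upper bound.* Put $e=\min(d,2n+1)$. We first find a line with contact order exactly $e$ at some point of $X$.

Let $W$ be the space of forms $G$ of degree $d$ such that $u^e$ divides $G(1,u,0,\dots,0)$. Consider the map
$$GL_{n+2}\times W\to\mathbb C[x]_d,\qquad(g,G)\mapsto G\circ g.$$
We compute its differential at $(1,G)$, where
$$G=x_0^{d-e}x_1^e+\sum_{0\le j<n,\ 2j<d}x_{j+2}\,x_1^{2j}x_0^{d-1-2j}.$$
The image contains $W$ and all $x_a\,\partial G/\partial x_b$. In $\mathbb C[x]_d/W=\mathbb C[u]/(u^e)$, these give $u^{e-1}$, and also $u^{2j}$ and $u^{2j+1}$ for every $j$ in the sum. They span the quotient, so the map is dominant.

It remains dominant on the open set where the coefficient of $u^e$ is nonzero. It is defined over $\mathbb Q$, so the image of this open set contains the equation of $X$. We obtain a line $\ell\not\subset X$ meeting $X$ in at most $d-e+1=\max(1,d-2n)$ points.

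Intersect $X$ with a general flag $\ell\subset\mathbb P^2\subset\dots\subset\mathbb P^{n+1}$. The positive-dimensional sections are smooth off $\ell$ by Bertini. They are smooth at each point of $\ell\cap X$, because a general plane through $\ell$ is not contained in the tangent hyperplane there. Being smooth hypersurfaces, they are irreducible. Proposition 3.1 applies. ∎

### Proof of Theorem E

Choose a countable algebraically closed field $k_0$ over which $Y$ and the $p$-form $\omega$ are defined. View $\omega$ as an absolute form over $k_0$. Let $(y_1,\dots,y_s)$ be a generic point of $Y^s$ over $k_0$, and let $\pi:X\to Y$ be the blow-up of these points.

For a field $k_0\subset k_1\subset\mathbb C$, let $W(k_1)\subset\Omega^1_{\mathbb C/k_0}$ be the span of $dk_1$. Its dimension is $\operatorname{trdeg}_{k_0}k_1$. If $y$ is defined over $k_1$, then $\omega(y)\in\bigwedge^pW(k_1)$. The spaces $W_j=W(k_0(y_j))$ are linearly independent, and $\omega(y_j)\ne0$.

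Suppose $X$ has a semi-toric degeneration with $r$ components. Write the bundle in Corollary 2.2 as $L=\pi^*M-\sum b_jE_j$, with $b_j>0$. Pushing the relation forward to $Y$ and applying $\omega$ gives
$$\sum_j b_j^n\,\omega(y_j)=\omega(M^n)-\sum_i m_i\,\omega(\pi(x_i)).$$
The Picard scheme of $Y$ has dimension $q$. So $M$ and the points $\pi(x_i)$ are defined over an algebraically closed field $k_1$ of transcendence degree at most $q+nr$ over $k_0$. The right side lies in $\bigwedge^pW(k_1)$.

Contract the left side with $p-1\ge1$ covectors that vanish on all $W_i$ with $i\ne j$. These contractions lie in $W(k_1)$. Since $\omega(y_j)$ is a nonzero $p$-vector, they span a subspace of $W_j$ of dimension at least $p$. Summing over $j$ gives $ps\le q+nr$. ∎

## 5. Dependence on the ground field

We use the Mordell–Lang theorem for curves, due to Faltings and Raynaud (see [Mc]), in the following form.

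**(ML)** *Let $C$ be a smooth projective curve of genus at least $2$ in characteristic zero. A finite-dimensional subspace of $\operatorname{Pic}(C)_{\mathbb Q}$ contains the classes of only finitely many points of $C$.*

We also use standard facts about cones. Let $R$ be the section ring of an ample bundle on a smooth projective variety of positive dimension. Let $X=\operatorname{Proj}R[y_1,\dots,y_j]$, with $j\ge1$ and $\deg y_i=1$. Then $X$ is normal and $\mathcal O_X(1)$ is invertible.

Moreover, $\operatorname{Pic}X=\mathbb Z\cdot\mathcal O_X(1)$, and this remains true after field extension. Indeed, the complement of the prime divisor $\{y_1=0\}$ is the spectrum of a normal graded domain, whose Picard group is trivial.

### Proof of Theorem B

*(1)⇒(2).* This argument works for all $n\ge1$. Embed $X=\operatorname{Proj}R$ by $L=\mathcal O_X(a)$. Bertini's irreducibility theorem holds in every characteristic. So successive general hyperplane sections, with their reduced structures, give $Y_1,\dots,Y_{n-1}$ as in Proposition 3.1.

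Let $x$ be a smooth point of the integral curve $C=Y_{n-1}$, and put $b=\deg L|_C$. The bundle $L|_C(-bx)$ is an $\overline{\mathbb F}_p$-point of the algebraic group $\operatorname{Pic}^0(C)$, so it is torsion. Hence a power of $L|_C$ has a section vanishing only at $x$. Apply Proposition 3.1 with $Y_n=\{x\}$.

*(2)⇒(3).* This is Step 4 of the proof of Proposition 3.1.

*(3)⇒(1).* Suppose $k$ is not algebraic over a finite field. We first find a smooth curve $C$ and an ample bundle $M$ whose class in $\operatorname{Pic}(C)_{\mathbb Q}$ is not a multiple of a point.

In characteristic zero, take any $C$ of genus at least $2$. By (ML), some point $c$ has class outside $\mathbb QK_C$. By (ML) again, $M=K_C+jc$ works for large $j$.

In characteristic $p$, take $C$ of genus at least $2$ over $\overline{\mathbb F}_p$. Choose an irreducible curve $B\subset\operatorname{Pic}^1(C)$ over $\overline{\mathbb F}_p$ that is not a translate of $C$. Let $M\in B(k)\setminus B(\overline{\mathbb F}_p)$. If $M$ were the class of a point in $\operatorname{Pic}(C_k)_{\mathbb Q}$, then $M\in C+\tau$ for a torsion point $\tau$. Torsion points are defined over $\overline{\mathbb F}_p$, and $M$ is a generic point of $B$ over that field. So $B=C+\tau$, a contradiction.

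Replace $M$ by a very ample power, and let $R$ be its section ring. Put $X=\operatorname{Proj}R[y_1,\dots,y_{n-1}]$. It is resolved by the projective bundle
$$f:\mathbb P(M\oplus\mathcal O_C^{\,n-1})\to C,$$
and $\mathcal O_X(1)$ pulls back to the tautological class $\zeta$. We have $f_*(\zeta^n)=M$.

Every ample bundle on $X_{\mathbb K}$ is a power of $\mathcal O(1)$. If $X$ had a toric degeneration, Theorem 2.1 would make $M$ a rational multiple of a point. ∎

Theorem B has a consequence over all algebraically closed fields.

**Corollary 5.1.** *Every graded domain has the same Hilbert function as some finitely generated graded subsemigroup of a lattice.*

*Proof.* Graded domains of dimension at most one are already semigroup algebras. Otherwise, spread $R$ out over a finitely generated subring of $k$. After localizing, the family is flat with geometrically integral fibres. A geometric closed fibre is a graded domain over some $\overline{\mathbb F}_p$ with the same Hilbert function. Take the value semigroup of a Khovanskii-finite valuation on it. ∎

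## 6. A variety that does not deform to a toric variety

The example is a cone over a threefold that maps to a curve $C$. We need the curve and the obstruction class to stay fixed under deformation. Belyi's theorem will fix the curve. The fact that $K_C$ has more sections than its nontrivial degree-zero twists will fix the class.

### The construction

Let $C$ be a smooth curve over $\overline{\mathbb Q}$ of genus $g\ge2$. By (ML), choose $c\in C(\overline{\mathbb Q})$ with class outside $\mathbb QK_C$. Take a nonconstant function $\varphi$ over $\overline{\mathbb Q}$ whose only pole is $c$. Belyi's construction [Be] gives a rational function $\rho$ such that $\rho\circ\varphi:C\to\mathbb P^1$ has three branch points.

Let $D\to\mathbb P^1$ be the Galois closure, with group $G$ and induced map $q:D\to C$. By Riemann–Hurwitz, $K_D$ is a rational multiple of the pullback of $\mathcal O(1)$. Hence
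$$q_*K_D=(\deg K_D)\,[c]\quad\text{in }\operatorname{Pic}(C)_{\mathbb Q}.$$

Choose a smooth projective curve $W$ of genus at least $2$ with a free $G$-action. Put $Q=(D\times W)/G$. This is a smooth surface with $K_Q$ ample. A point of $W$ identifies $D$ with a fibre of $Q\to W/G$, and $K_Q|_D=K_D$.

Let $\Gamma\subset C\times D\subset C\times Q$ be the graph of $q$. Let $V$ be the blow-up of $C\times Q$ along $\Gamma$, with exceptional divisor $E$ and projection $f:V\to C$. Put
$$A=K_Q^{\,m},\qquad L=(K_C\boxtimes A)(-E).$$

The fibres of $V\to Q$ are $C$ or $C\cup\mathbb P^1$. The degrees of $L$ on their components are $2g-2$, or $2g-3$ and $1$. So $L$ is ample for $m\gg0$. We also take $m$ large enough that $H^0(A(-D))\ne0$ and $H^1(A(-D))=0$.

Write $H=K_C\boxtimes A$. The push-forward of $L^3$ to $C\times Q$ is $H^3-3H|_\Gamma+c_1(N_\Gamma)$, and adjunction gives $c_1(N_\Gamma)=-q^*K_C$. Therefore
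$$\delta:=f_*(L^3)=\bigl(3m^2K_Q^2-4\deg q\bigr)K_C-3m\,q_*K_D.\tag{6.1}$$
This class lies in the plane spanned by $K_C$ and $[c]$. The ratio of its two coordinates tends to infinity in absolute value as $m\to\infty$. By (ML), we can fix a large $m$ such that **$\delta$ is not a rational multiple of a point of $C(\mathbb C)$.**

**Lemma 6.1.** *Let $(V_t,L_t)$ be a deformation of $(V,L)$ over a disc. If $t$ is small and $h^0(L_t)\ge h^0(L)$, there is a morphism $f_t:V_t\to C$ with $f_{t*}(L_t^3)=\delta$.*

*Proof.* A small deformation of a blow-up with smooth centre is the blow-up of a deformation of the base along a deformation of the centre [FN, Ho]. Denote these deformations by $P_t$ and $\Gamma_t$.

The étale $G$-cover $C\times D\times W$ deforms with $P_t$. Small deformations of products of curves of genus at least $2$ are products, so the cover is $C_t\times D_t\times W_t$. The deck transformations still act factor by factor, and trivially on $C_t$. The cover $D_t\to D_t/G=\mathbb P^1$ has three branch points and constant monodromy, so $D_t=D$. Thus $P_t=C_t\times Q_t$, with $Q_t=(D\times W_t)/G$.

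The curve $\Gamma_t$ lifts to the product. Its projections to $D$ and $W_t$ have degrees $1$ and $0$. So it is the graph of a map $q_t:D\to C_t$, lying over one point of $W_t$.

The kernel of the induced map of Jacobians $J(D)\to J(C_t)$ is determined by the map on integral homology, so it is constant. Since $C_t$ is the image of $D$ in the quotient, $(C_t,q_t)=(C,q)$.

We can now write $L_t=(M_t\boxtimes A_t)(-E_t)$. Here $M_t$ is a deformation of $K_C$, and $A_t$ is a deformation of $A$ differing from $K_{Q_t}^m$ by an element of $\operatorname{Pic}^0(Q_t)$. Since $H^1(\mathcal O_D)^G=0$, every such element comes from $W_t/G$. Hence $A_t|_D=K_D^m$.

Restriction to the divisor $C\times D$ gives
$$h^0(L_t)\le h^0(M_t)\,h^0(A_t(-D))+h^0\bigl(C\times D,(M_t\boxtimes K_D^m)(-\Gamma)\bigr).$$
Equality holds at $t=0$, because $H^0(A)\to H^0(A|_D)$ is onto. All three dimensions on the right are upper semicontinuous, and $h^0(A(-D))>0$. So the hypothesis forces $h^0(M_t)\ge g$, which means $M_t=K_C$. The computation of (6.1) now applies unchanged. ∎

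### Proof of Theorem C

Let $R$ be the section ring of $(V,L)$, and put $X=\operatorname{Proj}R[y]$. This is a normal fourfold, singular only at its vertex, with $V=\{y=0\}$.

Suppose a flat projective family over an irreducible variety contains both $X$ and a toric variety. Pass to the normalization of an irreducible curve through the two points. We obtain $\mathcal X\to T$, with $T$ a smooth connected curve, $X_0=X$, and $X_1$ toric. Let $\mathcal H$ be relatively very ample. Then $\mathcal H|_X=\mathcal O_X(e)$ for some $e>0$.

*Step 1: the divisor $V$ deforms.* Over a small disc around $0$, the total space retracts onto $X$. So $c_1(\mathcal H)$ is divisible by $e$ there, and the Kummer sequence gives an $e$-th root $\mathcal N$ of $\mathcal H$. Since $\operatorname{Pic}X$ is torsion-free, $\mathcal N|_X=\mathcal O_X(1)$.

The ring $R$ is normal, so $R[y]$ has depth at least $3$. Hence $H^1(X,\mathcal O_X(1))=0$, and all sections of $\mathcal O_X(1)$ extend to $\mathcal N$ near $t=0$.

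An extension of $y$ cuts out smooth ample divisors $V_t\subset X_t$ deforming $V$. For small $t$, the fibre $X_t$ is integral and smooth along $V_t$. The bundle $L_t=\mathcal N|_{V_t}$ satisfies
$$h^0(L_t)\ge h^0(X_t,\mathcal N_t)-1=h^0(L).$$
Lemma 6.1 gives $f_t:V_t\to C$ with $f_{t*}(L_t^3)=\delta$.

*Step 2: $f_t$ extends to a resolution of $X_t$.* Let $\pi:X'\to X_t$ be a projective resolution that is an isomorphism over the smooth locus. The divisor $V_t\subset X'$ is big and nef. Kawamata–Viehweg vanishing gives $H^i(\mathcal O_{X'})\cong H^i(\mathcal O_{V_t})$ for $i=1,2$. By Hodge symmetry, restriction is bijective on holomorphic $1$-forms and $2$-forms.

In particular, $\operatorname{Alb}V_t\to\operatorname{Alb}X'$ is an isogeny. Embed $C$ in its Jacobian $J$. For some $N>0$, the map $[N]\circ f_t$ extends to $a:X'\to J$. The pullback of any holomorphic $2$-form on $J$ vanishes on $V_t$, hence on $X'$. So $a(X')$ is the curve $[N](C)$.

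No nonzero translation preserves $C$, so $C$ is the normalization of $[N](C)$. Thus $f_t$ extends to $f':X'\to C$, and
$$f'_*\bigl((\pi^*\mathcal H_t)^4\bigr)=e^4f_{t*}(L_t^3)=e^4\delta.\tag{6.2}$$

*Step 3: the contradiction.* Choose a countable algebraically closed field $k_0\subset\mathbb C$ over which the family and $\mathcal H$ are defined. Take $t$ in the disc generic over $k_0$. Let $\mathbb K$ be the completion of $\mathbb C(T)$ at the point $1$.

Embed $k_0(T)$ in $\mathbb C$ by evaluation at $t$. Then $\mathbb C$ and $\overline{\mathbb K}$ are isomorphic over $k_0(T)$, since both are algebraically closed of cardinality the continuum. Such an isomorphism identifies $X_t$ with $\mathcal X_{\overline{\mathbb K}}$, and it preserves $C$ and $\delta$.

So after a finite extension of $\mathbb K$, the generic fibre has a resolution and a map to $C_{\mathbb K}$ satisfying (6.2). The special fibre is the toric variety $X_1$. Theorem 2.1 makes $e^4\delta$ a multiple of a point, contradicting the choice of $m$. ∎

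## 7. K3 surfaces and Fano manifolds

Over $\mathbb C$, the torsion condition used in §5 must be arranged by moving the curve. We use the following case of Gao's theorem [Ga, Theorem 1.1].

**(G)** *Let $\mathcal J\to U$ be a principally polarized abelian scheme of relative dimension $g$ over a complex variety, with geometrically simple generic fibre. Let $Z\subset\mathcal J$ be an irreducible closed subvariety that dominates $U$ with positive-dimensional fibres. If the image of $Z$ in the universal abelian variety has dimension at least $g$, then the Betti map on $Z$ has real rank $2g$ somewhere.*

The Betti map records real coordinates with respect to a local basis of the period lattice. Where it has rank $2g$, it is open and therefore takes rational values. So $Z$ contains a torsion point.

### Proof of Theorem D

First let $X$ be a surface as in (1) or (2). For $m\gg0$, let $U\subset|mL|$ parametrize the smooth curves. Let $g$ be their genus, and let $\mathcal J\to U$ be their Jacobian.

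Since $H^1(X,\mathbb Q)=0$, all of the first cohomology of these curves is vanishing cohomology. The monodromy is therefore Zariski dense in the symplectic group [De, Théorème 4.4.1]. Hence the generic fibre of $\mathcal J$ is geometrically simple.

Let $Z\subset\mathcal J$ be the image of the universal curve under
$$(C,x)\longmapsto L|_C\otimes\mathcal O_C\bigl(-(L\cdot C)\,x\bigr).$$
Its fibres over $U$ are curves.

The kernel of the Kodaira–Spencer map $H^0(N_C)\to H^1(T_C)$ has dimension at most $h^0(T_X|_C)$. For $m\gg0$ this equals $h^0(T_X)$, by Serre duality and vanishing. By Torelli, the image of $Z$ in the universal abelian variety has dimension at least
$$\dim|mL|-h^0(T_X)+1=g+\bigl(\chi(\mathcal O_X)-1-m\,K_X\cdot L-h^0(T_X)\bigr).$$
The term in parentheses is $1$ for a K3 surface and $0$ for an Enriques surface. It is positive for $m\gg0$ when $K_X\cdot L<0$.

By (G), there are a smooth curve $C\in|mL|$ and a point $x\in C$ such that a power of $L|_C$ has a section vanishing only at $x$. Apply Proposition 3.1 to $X\supset C\supset\{x\}$.

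In case (3), $|L|$ has a smooth member, by Shokurov [Sh] for $n=3$ and Mella [Me] for $n\ge4$. By adjunction we can iterate, obtaining a chain of smooth irreducible sections that ends in a K3 surface. Append the flag just constructed and apply Proposition 3.1. ∎

## 8. What remains open

The counterexamples in Theorems B and C are singular. I do not know whether every *smooth* variety over $\overline{\mathbb Q}$ has a toric degeneration, or whether Theorem C has a smooth analogue. The obstruction of §2 vanishes for rationally connected varieties, so existence for arbitrary Fano manifolds is not decided here. The toric fibres in Theorem D need not be normal.

## References

- [An] D. Anderson, *Okounkov bodies and toric degenerations*, Math. Ann. 356 (2013).
- [AKL] D. Anderson, A. Küronya, V. Lozovanu, *Okounkov bodies of finitely generated divisors*, IMRN (2014).
- [Be] G. Belyi, *On Galois extensions of a maximal cyclotomic field*, Izv. Akad. Nauk SSSR 43 (1979).
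- [CFL] R. Chirivì, X. Fang, P. Littelmann, *Seshadri stratifications and standard monomial theory*, Invent. Math. 234 (2023).
- [CLS] X. Chen, J. Lewis, M. Sheng, *Rationally inequivalent points on hypersurfaces in $\mathbb P^n$*, arXiv:1707.02036.
- [De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).
- [EH] L. Escobar, M. Harada, *Wall-crossing for Newton–Okounkov bodies and the tropical Grassmannian*, IMRN (2022).
- [EHM] L. Escobar, M. Harada, C. Manon, *Geometric families of degenerations from mutations of polytopes*, arXiv:2408.01785.
- [Fa] N. Fakhruddin, *Zero cycles on generic hypersurfaces of large degree*, arXiv:math/0208179.
- [FN] A. Fujiki, S. Nakano, *Supplement to "On the inverse of monoidal transformation"*, Publ. RIMS 7 (1971/72).
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [Ga] Z. Gao, *Generic rank of Betti map and unlikely intersections*, Compos. Math. 156 (2020); arXiv:1810.12929.
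- [HK] M. Harada, K. Kaveh, *Integrable systems, toric degenerations and Okounkov bodies*, Invent. Math. 202 (2015).
- [HKM] Y. Huang, B. Kadets, O. Martin, *Low degree subvarieties of universal hypersurfaces*, arXiv:2506.08848.
- [Ho] E. Horikawa, *On deformations of holomorphic maps III*, Math. Ann. 222 (1976).
- [IL] N. Ilten, O. Lautsch, *Toric degenerations of low degree hypersurfaces*, arXiv:2208.11645.
- [IW] N. Ilten, M. Wrobel, *Khovanskii-finite valuations, rational curves, and torus actions*, arXiv:1807.08780.
- [Jo] S.-Y. Jow, *Fano varieties with finitely generated semigroups in the Okounkov body construction*, arXiv:1511.01197.
- [KM] K. Kaveh, C. Manon, *Khovanskii bases, higher rank valuations and tropical geometry*, arXiv:1610.00298.
- [KMM] K. Kaveh, C. Manon, T. Murata, *On degenerations of projective varieties to complexity-one $T$-varieties*, arXiv:1708.02698.
- [Mc] M. McQuillan, *Division points on semi-abelian varieties*, Invent. Math. 120 (1995).
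- [Me] M. Mella, *Existence of good divisors on Mukai varieties*, J. Algebraic Geom. 8 (1999).
- [Mu] D. Mumford, *Rational equivalence of 0-cycles on surfaces*, J. Math. Kyoto Univ. 9 (1969).
- [Sh] V. Shokurov, *Smoothness of a general anticanonical divisor on a Fano variety*, Izv. Akad. Nauk SSSR 43 (1979).
- [Vo] C. Voisin, *On a conjecture of Clemens on rational curves on hypersurfaces*, J. Differential Geom. 44 (1996); correction, 49 (1998).
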